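# Nowhere-zero tensions and large girth: three colours suffice for degree five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree five and sufficiently large girth is 3-colourable. Equivalently, it has an orientation with a $\mathbb Z_3$-tension-continuous mapping to a single edge. The result holds for list and correspondence colourings too, and it fails for degree six. It follows from a general theorem: if the random walk on a vertex-transitive graph $H$ is non-reconstructible on the $d$-regular tree, then all graphs of maximum degree $d$ and large girth are homomorphic to $H$. For three colours we use the recent determination of the three-state reconstruction threshold.

**MSC** 05C15, 05C21, 05C80, 60K35

## 1 Introduction

Graphs of large girth are a main source of obstructions in the homomorphism order and in the order given by tension-continuous ($TT$) mappings. Nešetřil and Šámal [19] use them to show that the $TT$ order is dense and has no nontrivial finite dualities. Their constructions need large degrees. With bounded degree the question is reversed: which graphs $H$ receive *every* graph of maximum degree $d$ and large enough girth? The best known instance is Nešetřil's Pentagon Problem, where $H=C_5$ and $d=3$ (see [6]).

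The smallest instance is the triangle. A graph is homomorphic to $K_3$ exactly when it has a nowhere-zero $\mathbb Z_3$-tension. By Brooks' theorem this holds for all triangle-free graphs of maximum degree three. Random 6-regular graphs show that it fails for degree six. We determine where the change occurs.

**Theorem 1.** *There is an integer $g$ such that every graph of maximum degree at most five and girth at least $g$ is 3-colourable. Moreover, given permutations $\pi_{uv}=\pi_{vu}^{-1}$ of the three colours on its edges, it has a colouring $\sigma$ with $\sigma(u)\ne\pi_{uv}\sigma(v)$ for every edge $uv$. Five cannot be replaced by six, even in the first statement.*

The second statement is correspondence colouring in the sense of [8].

**Corollary 2.** *Let $G$ be a graph as in Theorem 1.*

1. *For every orientation of $G$ and every $w:E(G)\to\mathbb Z_3$, some $\mathbb Z_3$-tension differs from $w$ on every edge.*
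2. *Some orientation of $G$ has a $TT_3$ mapping to $\vec K_2$.*
3. *$G$ is 3-choosable.*

The method is not tied to the triangle. Colour the $d$-regular tree by running a random walk on $H$ outwards from a root. The walk is *non-reconstructible* if the colours at distance $r$ carry vanishing information about the root as $r\to\infty$. The next result is a special case of Theorem 5.

**Theorem 3.** *Let $H$ be a connected, non-bipartite, vertex-transitive graph whose simple random walk is non-reconstructible on the $d$-regular tree. Then every graph of maximum degree at most $d$ and sufficiently large girth is homomorphic to $H$.*

**Corollary 4.** *For all large $\Delta$, every graph of maximum degree $\Delta$ and sufficiently large girth has correspondence chromatic number at most $\Delta/(\ln\Delta+0.3)$.*

The closest earlier work is the following.

- Grünbaum [12] conjectured that there are $d$-regular $d$-chromatic graphs of arbitrarily large girth. Kostochka showed that large girth forces $\chi\le d/2+2$ (see [14]), which gives four colours for degree five. Kim [16] proved $\chi\le(1+o(1))d/\ln d$ for girth five, and Bernshteyn [3] proved the correspondence version for triangle-free graphs.
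- Shi and Wormald [22] proved that random 4-regular graphs are almost surely 3-chromatic and random 6-regular graphs are almost surely 4-chromatic. Díaz et al. [7] treated random 5-regular graphs under a numerically supported hypothesis.
- Mézard and Montanari [17] predicted the reconstruction threshold of the three-state symmetric chain. It was established in the preprint [20]. **Theorem 1 and Corollary 2 depend on that result**, which we state as Theorem 16. Theorem 3 and Corollary 4 do not.
- Producing tree-indexed chains by local rules is studied in [2] and, for the Ising model, in [18, 21]. We borrow the first-moment bound on entropy from [2, 4] and the monotonicity of free energy under resampling from [13, 23]. Repairing a colouring on a small sparse set goes back to Łuczak [25], and colouring along long threads is as in [10].

Section 2 contains the definitions and the general statement. In Section 3 we approximate the random walk colouring by local rules, which leave a small proportion of bad edges. In Section 4 we remove all the errors, in every graph of large girth. Section 5 contains the applications. In Section 6 we discuss what remains open; in particular, we do not settle the Pentagon Problem.

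## 2 Definitions & Basic Properties

### 2.1 Basic notions

Fix $d\ge3$ and put $b=d-1$. Let $T$ be the infinite $d$-regular tree, $o$ a vertex of $T$, and $B_r$ the ball of radius $r$ around $o$.

The *branch* of a directed edge $e=(u,v)$ is the component of $T-uv$ containing the *head* $v$. Its *level* $j$ consists of its vertices at distance $j$ from $v$. The *children* of $e$ are the $b$ edges $(v,w)$ with $w\ne u$. In a $d$-regular graph of large girth we use the same words for the first levels.

Let $H$ be a finite connected non-bipartite graph on a set $\Omega$ of $q$ *colours*. Let $\Gamma$ be a transitive group of automorphisms of $H$. Fix $L\ge1$ such that any two colours are joined in $H$ by a walk of length $L$.

A *twist* of a graph $G$ assigns elements $\pi_{uv}=\pi_{vu}^{-1}\in\Gamma$ to its directed edges. A map $\sigma:V(G)\to\Omega$ *satisfies* the edge $uv$ if $\sigma(u)$ is adjacent to $\pi_{uv}\sigma(v)$. It is a *twisted homomorphism* if it satisfies all edges.

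A twist can be removed on any rooted subtree of $G$. Let $\pi_v$ be the product of the twists along the path from the root to $v$, and replace $\sigma(v)$ by $\pi_v\sigma(v)$. We call this *straightening*.

We let $G_n$ be the random $d$-regular multigraph obtained by pairing $dn$ half-edges uniformly at random, with $n$ even. For fixed $r$, all but $o(n)$ of its $r$-balls are trees, in expectation (see [26]).

### 2.2 Definitions

Let $P$ be a symmetric, $\Gamma$-invariant stochastic matrix on $\Omega$ that is positive exactly on the edges of $H$. For $0\le t\le1$ put
$$P_t(a,a')=tP(a,a')+(1-t)/q .$$
Let $\mu_t$ be the law of the following random colouring of $T$: the colour of $o$ is uniform, and each other vertex obtains its colour from its parent according to $P_t$. Its law on one edge is $\nu_t=P_t/q$.

We call $P_t$ *non-reconstructible* if, under $\mu_t$, the conditional law of the colour of the head of an edge, given level $r$ of its branch, tends in probability to the uniform law. By the Kesten–Stigum theorem [15], this implies $b\lambda^2\le1$ for every eigenvalue $\lambda$ of $P_t$ on the vectors with sum zero.

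Given a colouring $\sigma$ and an edge $e=(u,v)$, an *$r$-patch* on $e$ is a (twisted) homomorphism to $H$ that is defined on $u$ and on levels $0,\dots,r$ of the branch, and agrees with $\sigma$ on level $r$. The edge is *$r$-free* if $r$-patches can give $u$ every colour. Let $\eta_r$ be the $\mu_1$-probability that a given edge is not $r$-free. We call $P$ *unfrozen* if $\eta_r\to0$.

**Theorem 5.** *Suppose that $P_t$ is non-reconstructible for every $t<1$ and that $P$ is unfrozen. Then there is $g$ such that every twisted graph of maximum degree at most $d$ and girth at least $g$ has a twisted homomorphism to $H$.*

Give the vertices of $T$ independent uniform *labels* $(\omega_v,\gamma_v)\in[0,1]\times\Gamma$. A *rule* of radius $\rho$ computes the colour of each vertex, measurably, from the isomorphism type of its labelled $\rho$-ball. We require equivariance: replacing every $\gamma_v$ by $\gamma\gamma_v$ replaces every colour $a$ by $\gamma a$. For example, $\sigma(v)=\gamma_va_0$ with a fixed $a_0\in\Omega$ is a rule.

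Let $\mathcal L$ be the weak closure of the set of laws of colourings produced by rules. It is compact, and its members are invariant under $\operatorname{Aut}(T)$ and $\Gamma$.

### 2.3 Basic properties

**Lemma 6.** *If $P$ is non-reconstructible, then both hypotheses of Theorem 5 hold.*

*Proof.* To generate $\mu_t$, keep each edge with probability $t$ and run independent $P$-chains on the components. Given the kept edges, all the information that level $r$ has about the head lies in a subset of level $r$ of a $P$-chain. So $P_t$ is non-reconstructible.

If the conditional law of the head is close to uniform, then every colour of the head is compatible with level $r$, and the edge is $r$-free. ∎

The next two lemmas concern a *field* $(y_e)$ of bounded vectors on the directed edges, or a set $W$ of vertices. In both cases the object is a measurable $\operatorname{Aut}(T)$-equivariant function, either of the labels or of a colouring with law in $\mathcal L$.

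Such an object is a limit, in finite-dimensional distributions, of objects computed from the labels in balls of bounded radius. Indeed, first approximate it by a function of a bounded ball, and then approximate the colouring by a rule. So it suffices to prove the lemmas for objects of bounded radius.

Write $|\cdot|$ for the Euclidean norm and $\|y\|^2=\mathbb E|y_e|^2$. Let $(By)_e$ be the sum of $y_f$ over the children $f$ of $e$.

**Lemma 7.** *If $\mathbb Ey_e=0$, then $\|B^ky\|\le(k+1)\,b^{1+k/2}\|y\|$.*

*Proof.* By [1, Theorem 1.1], two functions of the restrictions of a factor of i.i.d. process to connected sets at distance $j\ge1$ have correlation at most $jb^{1-j/2}$ in absolute value. This applies to coordinates of $y$ on two edges. To see this, let each vertex record its own label and the labels of its neighbours, together with the values of $y$ on the edges to them.

Consider the descendants of $e$ in generation $k$. For $1\le i\le k$, at most $b^{k+i}$ ordered pairs of them have their last common ancestor $i$ generations above them. The edges in such a pair are at distance $2i-2$, so their correlation is at most $2ib^{2-i}$. Summing gives
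$$\|B^ky\|^2\le\Bigl(b^k+\sum_{i=1}^k2ib^{k+2}\Bigr)\|y\|^2\le(k+1)^2b^{k+2}\|y\|^2 .\qquad∎$$

Let $\deg_W(o)$ be the number of neighbours of $o$ in $W$, and put $c=2d+8$.

**Lemma 8.** *Let $0<\delta\le1$. If $\Pr[o\in W]<e^{-c/\delta}$, then*
$$\mathbb E\bigl[(\deg_W(o)-2)\mathbf 1_{o\in W}\bigr]\le\delta\Pr[o\in W].$$

*Proof.* Let $s\le e^{-c/\delta}n$. A fixed set of $s$ vertices of $G_n$ spans at least $m$ edges with probability at most $2^{ds}(2s/n)^m$. Hence some set of size $s$ spans at least $(1+\delta/2)s$ edges with probability at most
$$(en/s)^s\,2^{ds}(2s/n)^{(1+\delta/2)s}\le2^{-s}.$$

We may assume that $W$ has bounded radius and positive density. Construct it on $G_n$, at the vertices whose relevant ball is a tree. Its numbers of vertices and edges, divided by $n$, converge in probability to $\Pr[o\in W]$ and $\frac12\mathbb E[\deg_W(o)\mathbf 1_{o\in W}]$. The lemma follows. ∎

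## 3 Approximation by local rules

In this section $P_t$ is non-reconstructible for every $t<1$. We show that $\mu_1\in\mathcal L$, by increasing $t$ slowly and following the rules of largest free energy.

### 3.1 Free energy

Apply a rule $\Phi$ to $G_n$ with independent labels. Where the required ball is not a tree, use the colour $\gamma_va_0$. The frequencies of coloured balls converge in probability to their probabilities under the law $\mu$ of $\Phi$.

Let $\nu$ be the law of $\mu$ on one edge. It is symmetric and has uniform marginals. Write $\mathsf H$ for entropy and $D$ for relative entropy. For $t<1$ define
$$F_t(\Phi)=\liminf_n\frac1n\mathsf H(\sigma\mid G_n)+\frac d2\sum_{a,a'}\nu(a,a')\ln\bigl(qP_t(a,a')\bigr),\qquad F(t)=\sup_\Phi F_t(\Phi).$$

**Lemma 9.** *We have $F(t)\le\ln q$. If $F_t(\Phi_i)\to\ln q$, then the laws of the $\Phi_i$ converge to $\mu_t$.*

*Proof.* Let $\mu^\nu$ be the tree-indexed Markov chain with edge law $\nu$. Fix $r\ge1$. Let $\varepsilon$ be the largest difference between the probabilities of an isomorphism type of coloured $r$-ball under $\mu$ and under $\mu^\nu$.

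Let $N$ count the colourings of $G_n$ whose $r$-ball frequencies are within $o(1)$ of those of $\mu$. With probability $1-o(1)$ the rule produces one of them. Therefore $\mathsf H(\sigma\mid G_n)\le\ln\mathbb EN+o(n)$.

Fix a colouring of the $n$ vertices with asymptotically equal classes. Prescribe the numbers of edges between the classes, in proportions $\nu+o(1)$; there are polynomially many choices. By Stirling's formula, these numbers occur with probability
$$\exp\Bigl(-\frac{dn}2\sum\nu\ln(q^2\nu)+o(n)\Bigr).$$

Condition on this event. The graph can then be generated by taking a list of edges with the prescribed colours and assigning the half-edges of each colour to the ends of that colour by a uniform permutation. The expected $r$-ball frequencies tend to those of $\mu^\nu$. A transposition changes a bounded number of $r$-balls. By Azuma's inequality, the frequencies are within $o(1)$ of those of $\mu$ with probability at most $\exp(-c_r\varepsilon^2n+o(n))$, where $c_r>0$ depends only on $r$ and $d$.

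Summing over at most $q^n$ colourings gives
$$F_t(\Phi)\le\ln q-\frac d2D(\nu\,\|\,\nu_t)-c_r\varepsilon^2 .$$
Both assertions follow. ∎

Call a law *$t$-Gibbs* if the conditional law of $\sigma(v)$, given all other colours, is
$$\kappa_v(a)\propto\prod_{u\sim v}P_t(a,\sigma(u)).$$
For $t<1$ the weights are positive, so the corresponding formula then holds for every finite set of vertices [11, Theorem 1.33].

**Lemma 10.** *Let $t<1$. If $F_t(\Phi_i)\to F(t)$ and the laws of the $\Phi_i$ converge, then their limit is $t$-Gibbs.*

*Proof.* Fix $r\ge1$. For a law $\mu$ put
$$J_r(\mu)=\mathbb E\,D\bigl(\text{law of }\sigma(o)\text{ given the colours on }B_r\setminus\{o\}\ \big\|\ \kappa_o\bigr).$$
This is a continuous function of $\mu$.

Given a rule $\Phi$ with law $\mu$, split each $\omega_v$ into three independent uniform variables. Use the first ones to run $\Phi$. Let $U$ consist of the vertices whose second variable is the largest in their $r$-ball. Use the third variables to resample the colour of each $v\in U$ from $\kappa_v$, listing the colours in a fixed order translated by $\gamma_v$. This defines a rule $\Phi'$.

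Carry this out on $G_n$, discarding from $U$ the vertices near short cycles. This changes the entropy and the edge term by $o(n)$. Fix $G_n$ and $U$. The resampling increases
$$\mathsf H(\sigma)+\mathbb E\sum_{uv\in E(G_n)}\ln\bigl(qP_t(\sigma(u),\sigma(v))\bigr)$$
by the expected relative entropy of $\sigma|_U$, given the other colours, with respect to $\prod_{v\in U}\kappa_v$.

Distinct vertices of $U$ are at distance greater than $r$. So by the chain rule and convexity, the increase is at least $|U|J_r(\mu)$. Removing the conditioning on $U$ can only increase the entropy. Hence
$$F_t(\Phi')\ge F_t(\Phi)+J_r(\mu)/|B_r| .$$
The limit law therefore has $J_r=0$ for every $r$, so it is $t$-Gibbs. ∎

### 3.2 The chain is isolated

Fix $t_1<1$ and let $t\le t_1$. Constants in this subsection depend only on $d$, $P$ and $t_1$.

Given a colouring, define vectors $m^r_e\in\mathbb R^\Omega$ whose entries have mean 1. For $e=(u,v)$ put $m^0_e=q\mathbf 1_{\sigma(v)}$ and
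$$m_e^{r+1}\propto\prod_{f\text{ child of }e}P_tm_f^r ,\tag{1}$$
where the product is coordinatewise. Under $\mu_t$, the vector $m_e^r/q$ is the conditional law of $\sigma(v)$ given level $r$. So non-reconstruction says that $\mathbb E_{\mu_t}|m^r_e-\mathbf 1|\to0$.

Under any $t$-Gibbs law, the conditional law of $\sigma(v)$, given all colours outside levels $0,\dots,r-1$, is proportional to $P_t(\sigma(u),\cdot)\,m_e^r$. These conditional laws form a backward martingale. Given $\sigma(u)$, they determine $m_e^r$ in a bi-Lipschitz way. Consequently $x_e=\lim_rm_e^r-\mathbf 1$ exists almost surely, and Jensen's inequality gives
$$\|x\|^2\le C_0\,\mathbb E|m_e^r-\mathbf 1|\qquad\text{for all }r\ge1.\tag{2}$$

If $x=0$ almost surely, then the law is $\mu_t$. Indeed, the conditional law of the colours on a ball, given all sufficiently distant colours, then tends to the law under $\mu_t$.

**Lemma 11.** *There is $\varepsilon>0$ with the following property. If $t\le t_1$ and $\mu\in\mathcal L$ is $t$-Gibbs with $\|x\|^2<\varepsilon$, then $\mu=\mu_t$.*

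*Proof.* Let $\lambda$ be the norm of $P_{t_1}$ on the vectors with sum zero. It bounds the norm of $P_t$ on that space. The Kesten–Stigum bound for a parameter in $(t_1,1)$ gives $\lambda\sqrt b<1$. Put
$$\theta_k=(k+1)b(\lambda\sqrt b)^k,\qquad\Theta=\sum_k\theta_k<\infty .$$

The vectors $\mathbf 1+x_e$ satisfy (1), and $|x_e|\le q$. The map in (1) has bounded first and second derivatives. When only one child $f$ has $x_f\neq0$, it gives $x_e=P_tx_f$. Therefore the remainder $y=x-P_tBx$ satisfies
$$|y_e|\le C\sum_{f\ne f'}|x_f||x_{f'}| ,\tag{3}$$
where the sum is over pairs of children of $e$. For every $K$ we have
$$x=(P_tB)^Kx+\sum_{k<K}(P_tB)^ky .\tag{4}$$
A $\Gamma$-equivariant field of vectors with sum zero has mean zero, because $\Gamma$ is transitive. By Lemma 7, $(P_tB)^k$ multiplies the norm of such a field by at most $\theta_k$.

*Step 1: a fixed share of the norm comes from values above a fixed threshold.* By (4), $\|x\|\le\Theta\|y\|$. By (3), for every $\tau_0>0$,
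$$\|y\|\le C'\tau_0\|x\|+C'\Pr[|x_e|>\tau_0]^{1/2}.$$
Fix $\tau_0$ with $\Theta C'\tau_0\le\frac12$. Then
$$\|x\|^2\le C_1\Pr[|x_e|>\tau_0].\tag{5}$$

*Step 2: such values require branching.* For a threshold $\tau>0$, call $e$ *large* if $|x_e|>\tau$. Call it a *fork* if it has two large children.

Let $|x_{e_0}|>\tau_0$, and let $e_{i+1}$ be a child of $e_i$ with the largest $|x|$. For a constant $C_2\ge1$ we have $|x_{e_i}|\le C_2|x_{e_{i+1}}|$. If $e_i$ is not a fork, we also have
$$|x_{e_i}|\le\lambda|x_{e_{i+1}}|+C_2\tau .$$
So if none of $e_i,\dots,e_{i+k-1}$ is a fork, then $|x_{e_i}|\le\lambda^kq+C_2\tau/(1-\lambda)$.

Choose $k_1$ with $\lambda^{k_1}q\le\tau_0/2$, and then $k_2$ with $\lambda^{k_2}q\le\tau_0C_2^{-k_1}/2$. Put $k_0=k_1+k_2$. There is a constant $\tau_1>0$ such that the following holds for all $\tau\le\tau_1$: the edges $e_0,\dots,e_{k_0}$ are large, there is a fork among the first $k_1$ of them, and there is another among the next $k_2$.

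*Step 3: large edges rarely lack large descendants.* Call a large edge *terminal* if it has no large descendant in the next $K$ generations. Let $y'_e=y_e$ if no child of $e$ is large, and $y'_e=0$ otherwise. At a terminal edge, (4) holds with $y'$ in place of $y$. By Markov's inequality and (3),
$$\Pr[e\text{ terminal}]\le2\theta_K^2\tau^{-2}\|x\|^2+C_3\,\tau^{-2}\,\mathbb E\bigl[|x_e|^4\mathbf 1_{|x_e|\le\tau}\bigr].$$

Sum the quantity $\tau^{-2}\mathbb E[|x_e|^4\mathbf 1_{|x_e|\le\tau}]$ over $\tau=2^{-i}\tau_1$ for $1\le i\le N$. The total is at most $\frac43\|x\|^2$. Given $\zeta>0$, we can therefore choose $N$ and then $K$, independently of $\mu$ and $t$, so that one of these $N$ thresholds satisfies
$$\Pr[e\text{ terminal}]\le\zeta\|x\|^2.\tag{6}$$
Fix this threshold $\tau$.

*Step 4: the branching is too dense.* Let $Z$ be the set of heads of terminal edges. Let $W_0$ be the set of vertices within distance $K$ of the head of a large edge. Then
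$$\Pr[o\in W_0]\le d|B_K|\tau^{-2}\|x\|^2 .$$
Let $W$ be the union of all nontrivial paths in $T[W_0]$ each of whose two ends is either infinite or a vertex of $Z$. Vertices of $W$ have degree at least one in $W$, and at least two if they are not in $Z$.

From any large edge we can pass repeatedly to a large descendant at most $K$ generations below. This gives a downward path in $W_0$ that is infinite or ends in $Z$.

Take two forks $e_i,e_j$ with $i<j$ from Step 2. Three such paths leave the head of $e_j$ along different edges. Two go through large children of $e_j$. The third goes up to the head of $e_i$ and then down through a large child of $e_i$ other than $e_{i+1}$. So the head of $e_j$ has degree at least three in $W$. Hence
$$\Pr[|x_e|>\tau_0]\le|B_{k_0}|\Pr[o\in W,\ \deg_W(o)\ge3].$$

If $\Pr[o\in W]<e^{-c/\delta}$, Lemma 8 bounds the last probability by $\Pr[o\in Z]+\delta\Pr[o\in W]$. Together with (5) and (6), this gives
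$$\|x\|^2\le C_1|B_{k_0}|\,d\,\bigl(\zeta+\delta|B_K|\tau^{-2}\bigr)\|x\|^2 .$$

Choose $\zeta$ first, which determines $N$ and $K$. Then choose $\delta$ so that the factor in front of $\|x\|^2$ on the right is less than 1 for all $\tau\ge2^{-N}\tau_1$. Finally choose $\varepsilon$ so that $\|x\|^2<\varepsilon$ forces $\Pr[o\in W_0]<e^{-c/\delta}$. Then $x=0$, and so $\mu=\mu_t$. ∎

### 3.3 Increasing the parameter

**Theorem 12.** *If $P_t$ is non-reconstructible for every $t<1$, then $\mu_1\in\mathcal L$.*

*Proof.* Fix $t_1<1$. The functions $t\mapsto F_t(\Phi)$ are uniformly Lipschitz on $[0,t_1]$, so $F$ is continuous there. The rule $\sigma(v)=\gamma_va_0$ shows that $F(0)=\ln q$. Let $t_0\le t_1$ be maximal such that $F=\ln q$ on $[0,t_0]$, and suppose that $t_0<t_1$.

For each $t$, choose rules $\Phi_i^t$ with $F_t(\Phi^t_i)\to F(t)$ whose laws converge to some $\mu^t\in\mathcal L$. By Lemma 10, $\mu^t$ is $t$-Gibbs. As $t\to t_0$ we have $\lim_iF_{t_0}(\Phi_i^t)\to\ln q$. Lemma 9 therefore gives $\mu^t\to\mu_{t_0}$.

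Use non-reconstruction at $t_0$ to choose $r$ for which the right side of (2), evaluated at $t_0$ and $\mu_{t_0}$, is less than the $\varepsilon$ of Lemma 11. For fixed $r$ this quantity is continuous in the parameter and the law. So Lemma 11 gives $\mu^t=\mu_t$ for all $t$ in some interval $[t_0,t_2]$ with $t_2>t_0$.

For $s,t$ in this interval,
$$F(s)\ge\lim_iF_s(\Phi_i^t)=F(t)-\frac d2D(\nu_t\,\|\,\nu_s)\ge F(t)-C(s-t)^2 .$$
The same holds with $s$ and $t$ exchanged. Thus $F$ has derivative zero on $[t_0,t_2]$, contrary to the choice of $t_0$.

So $F(t)=\ln q$ for all $t<1$, and Lemma 9 gives $\mu_t\in\mathcal L$. Let $t\to1$. ∎

## 4 From local rules to homomorphisms

Theorem 12 gives rules that make few errors. It gives no relation between the error rate and the radius, so the local lemma cannot be applied to the errors themselves. Instead we apply it to certain structures that prevent the errors from being repaired.

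We use the following observation twice.

> (∗) Suppose that $a_r\to0$ and $a_{r+s}\le b^{2s}a_r^2$ for a fixed $s$. Then for every $C$ there are arbitrarily large $r$ with $a_r<e^{-Cr}$.

Indeed, the numbers $b^{2s}a_r$ are at least squared every $s$ steps.

### 4.1 Repairing a colouring

**Lemma 13.** *For every $r$ we have $\eta_{r+L}\le b^{2L}\eta_r^2$.*

*Proof.* Let $e=(u,v)$, and consider the $b^L$ edges that enter level $L$ of its branch. Suppose that all of them are $r$-free, except possibly one with head $w$.

Give $u$ any colour. Extend this along the path to $w$, which has length $L+1$, so that $w$ receives $\sigma(w)$. Keep $\sigma$ below $w$. Extend arbitrarily to a homomorphism on the rest of levels $0,\dots,L-1$, and finish with $r$-patches on the other edges. This shows that $e$ is $(r+L)$-free.

Given levels $0,\dots,L-1$, the $b^L$ branches are independent. By transitivity of $\Gamma$, each of their edges fails to be $r$-free with conditional probability $\eta_r$. A union bound over pairs finishes the proof. ∎

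Fix $R\ge L$ and put $\ell=4R+4$. Let $\sigma$ be any map to $\Omega$ from the vertices of $T$, or of a twisted $d$-regular graph of girth greater than $2\ell$. Call a vertex $u$ *bad* if some edge $(u,v)$ is not satisfied or is not $R$-free. Let $W$ be the set of vertices within distance $R+L$ of a bad vertex. A *thread* in a graph is a path with $\ell$ internal vertices, all of degree two.

**Lemma 14.** *Let $G$ be a twisted $d$-regular graph of girth greater than $2\ell$. Suppose that every nonempty induced subgraph of $G[W]$ has a vertex of degree at most one or a thread. Then $G$ has a twisted homomorphism to $H$.*

*Proof.* Let $A$ be the set of vertices within distance $L$ of a bad vertex. A colour $a$ is *admissible* at $v$ in each of the following cases:

- $v\in A$;
- $a=\sigma(v)$;
- $v$ receives $a$ in an $R$-patch on some edge $(u,w)$ with $u\in A$.

Outside $W$ the only admissible colour at $v$ is $\sigma(v)$.

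*Claim 1. For every edge $vw$, every admissible colour at $v$ is compatible with some admissible colour at $w$.*

This is clear if $w\in A$. If $v\in A$ and $w\notin A$, then $v$ is not bad, and we use a patch on $(v,w)$. If $v\notin A$ and the colour is $\sigma(v)$, we use $\sigma(w)$. In the remaining case the colour comes from a patch in which $v$ lies at a level less than $R$. That patch also colours $w$.

*Claim 2. Admissible colours at the two ends of a path of length $\ell+1$ extend to an admissible colouring of the path that satisfies all its edges.*

If the path contains a bad vertex, then it contains $L+1$ consecutive vertices of $A$. Use Claim 1 to reach this segment from both ends. Complete the colouring by a walk of length $L$ in $H$, after straightening the segment.

Suppose now that the path has no bad vertex. Then $\sigma$ satisfies all its edges. It suffices to show that from each end we can return to $\sigma$ within $2R+1$ steps.

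If the end lies in $A$, use a patch on the first edge of the path; this takes $R+1$ steps. Otherwise, either its colour already agrees with $\sigma$, or it comes from a patch on an edge $(u,w)$ with $u\in A$. Follow this patch along the path. Either we reach its level $R$ within $2R$ steps, where it agrees with $\sigma$, or we reach $u$ within $R$ steps. In the latter case, continue with a patch on the next edge of the path. This proves Claim 2.

We now colour every induced subgraph of $G[W]$ admissibly, by induction on its order. Delete a vertex of degree at most one, or the internal vertices of a thread. Colour the rest, and extend by Claim 1 or Claim 2.

Having coloured $G[W]$, use $\sigma$ outside $W$. The edges leaving $W$ are satisfied by Claim 1, because their outer ends have only one admissible colour. The edges outside $W$ are satisfied because their ends are not bad. ∎

### 4.2 Excluding the obstructions

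For $r\le\infty$, an *$r$-bush* at an edge $(u,v)$ is a subtree $S$ of levels $0,\dots,r$ of its branch with the following properties:

- $v\in S$ and $S\subseteq W$;
- every vertex of $S$ at a level less than $r$ has a child in $S$;
- there are no $\ell$ consecutive vertices on a downward path that each have exactly one child in $S$.

**Lemma 15.** *Let $\sigma$ be produced on $T$ by a rule, and suppose that $\Pr[o\in W]<e^{-2cd\ell}$. Let $\beta_r$ be the probability that a given edge has an $r$-bush. Then for every $C$ there are arbitrarily large $r$ with $\beta_r<e^{-Cr}$.*

*Proof.* We first show that $\beta_r\to0$. Otherwise, by König's lemma, infinite bushes occur with positive probability.

Call a vertex of $W$ a *junction* if two of the edges leaving it have infinite bushes. Every infinite bush contains a junction. Let $W'$ be the union of all junctions and of all infinite bushes at edges leaving junctions. Then $W'\subseteq W$ and $\Pr[o\in W']>0$.

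Every vertex of $W'$ has degree at least two in $W'$. It is also within distance $\ell$, inside $W'$, of a vertex of degree at least three. A vertex of degree at least three can be a nearest such vertex for at most $1+d\ell$ vertices. Double counting gives
$$\mathbb E\bigl[(\deg_{W'}(o)-2)\mathbf 1_{o\in W'}\bigr]\ge\frac{\Pr[o\in W']}{1+d\ell}.$$
This contradicts Lemma 8 with $\delta=1/(2d\ell)$.

Membership in $W$ is determined by the labels within some distance $\rho'$. Put $s=\ell+\rho'$. An $(r+s)$-bush branches at a level less than $\ell$. So it contains two vertices of level $s$ at distance greater than $2\rho'$, and the edges entering them both have $r$-bushes. For a fixed pair of such vertices, these two events depend on disjoint sets of labels. Hence $\beta_{r+s}\le b^{2s}\beta_r^2$, and (∗) applies. ∎

**Proof of Theorem 5.** Since $P$ is unfrozen, Lemma 13 and (∗) give $R\ge L$ such that
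$$d\,|B_{R+L}|\,\eta_R<e^{-2cd\ell},\qquad\text{where }\ell=4R+4 .$$
Under $\mu_1$ all edges are satisfied, so the left side bounds $\Pr[o\in W]$. The event $o\in W$ depends on finitely many colours. By Theorem 12, some rule $\Phi$ also has $\Pr[o\in W]<e^{-2cd\ell}$.

Let $\rho'$ be as in the proof of Lemma 15. By that lemma we can choose $r$ with
$$e\,d\,|B_{2(r+\rho')}|\,\beta_r\le1 .$$
Let $g=2(r+\rho'+\ell)+2$.

Let $G$ be a twisted graph of maximum degree at most $d$ and girth at least $g$. It is a subgraph of a $d$-regular graph of girth at least $g$, by the standard construction that joins copies of $G$ along a regular graph of large girth (see [6]). Extending the twist arbitrarily, we may assume that $G$ is $d$-regular.

Give the vertices of $G$ independent labels. To colour $v$, straighten a ball around $v$, replace each $\gamma_w$ by $\pi_w\gamma_w$, and apply $\Phi$. By equivariance, the straightened colouring in a tree-like ball is the one produced by $\Phi$ from the modified labels, whichever root is used. The modified labels are again independent and uniform. Being bad is not affected by straightening.

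Consequently each directed edge of $G$ has an $r$-bush with probability $\beta_r$. This event depends only on the labels within distance $r+\rho'$ of its head. It is therefore independent of the family of all other such events, apart from at most $d|B_{2(r+\rho')}|-1$ of them. By the Lovász local lemma [9], there is a choice of labels for which $G$ has no $r$-bush.

For these labels the hypothesis of Lemma 14 holds. Indeed, suppose that a nonempty induced subgraph of $G[W]$ had minimum degree at least two and no thread. Following it for $r$ levels from any of its edges would give an $r$-bush. So Lemma 14 provides the required twisted homomorphism. ∎

Theorem 3 follows from Theorem 5 and Lemma 6, with $\Gamma=\operatorname{Aut}(H)$ and the trivial twist.

## 5 Complete graphs

### 5.1 Three colours

The three-state symmetric chain with parameter $\lambda$ has transition matrix $\lambda I+(1-\lambda)J/3$, where $J$ is the all-ones matrix. We use the following part of the main theorem of [20].

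**Theorem 16 ([20]).** *Let $b\ge2$, let $-\frac12<\lambda<1$, and suppose that $b\lambda^2<1$. Then the three-state symmetric chain with parameter $\lambda$ is non-reconstructible on the $b$-ary tree.*

Take $d=5$, $H=K_3$ and $\Gamma=S_3$, and let $P$ be the simple random walk. Then $P_t$ is the symmetric chain with parameter $-t/2$, and $b\lambda^2=t^2$. So Theorem 16 gives the first hypothesis of Theorem 5. The second can be checked directly.

**Lemma 17.** *For $d=5$, the simple random walk on $K_3$ is unfrozen.*

*Proof.* An edge fails to be $r$-free exactly when level $r$ of its branch determines the colour of its head. Level $r+1$ determines this colour exactly when each of the other two colours occurs at a child whose colour is itself determined.

There are four children, and each has a given one of these two colours with probability $\frac12$. Hence $\eta_0=1$, and with $p=\eta_r$ we have
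$$\eta_{r+1}=1-2\Bigl(1-\frac p2\Bigr)^4+(1-p)^4=p\Bigl(1-(1-p)^3-\frac{p^3}8\Bigr).$$
The function $(1-p)^3+p^3/8$ is bounded away from zero on $[0,1]$. So $\eta_r\to0$. ∎

**Proof of Theorem 1.** By Theorem 16 and Lemma 17, Theorem 5 applies. A twisted homomorphism to $K_3$ is precisely a colouring with $\sigma(u)\ne\pi_{uv}\sigma(v)$ on every edge. The trivial twist gives an ordinary 3-colouring.

For sharpness, a random 6-regular graph has chromatic number four with probability tending to one [22]. For fixed $g$, it has girth at least $g$ with probability bounded away from zero [26]. So there are 4-chromatic 6-regular graphs of arbitrarily large girth. ∎

**Proof of Corollary 2.** Identify the colours with $\mathbb Z_3$.

For part 1, put $\pi_{uv}(a)=a-w(uv)$ on each oriented edge $uv$. The tension $uv\mapsto\sigma(v)-\sigma(u)$ then differs from $w$ on every edge.

For part 2, take $w=0$ and reverse the edges on which the tension equals $-1$. In the resulting orientation all constant functions $E(G)\to\mathbb Z_3$ are tensions. This says that the mapping of $E(G)$ onto a single edge is $TT_3$ (see [5, 19]).

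For part 3, identify each list of three colours with $\mathbb Z_3$. On each edge, extend the partial bijection that pairs equal colours of the two lists to a permutation. ∎

### 5.2 Many colours

Sly [24] proved that the simple random walk on $K_k$ is non-reconstructible on the $b$-ary tree when
$$b\le k\bigl(\ln k+\ln\ln k+1-\ln2-o(1)\bigr)\qquad(k\to\infty).$$

**Proof of Corollary 4.** Put $k=\lfloor\Delta/(\ln\Delta+0.3)\rfloor$. Then $\ln k+\ln\ln k=\ln\Delta+o(1)$. Since $1-\ln2>0.3$, Sly's condition holds for $b=\Delta-1$ when $\Delta$ is large. Apply Lemma 6 and Theorem 5 with $H=K_k$ and $\Gamma=S_k$. ∎

## 6 Miscellanea

### 6.1 Odd cycles

For a non-bipartite graph $H$, let $d(H)$ be the largest $d$ such that all graphs of maximum degree $d$ and sufficiently large girth are homomorphic to $H$. Theorem 1 says that $d(C_3)=5$. Hatami's theorem that cubic graphs of large girth need not map to $C_7$ (see [6]) gives $d(C_{2k+1})=2$ for $k\ge3$. The pentagon is thus the only odd cycle for which the value is unknown.

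Theorem 5 does not decide it. The walk on $C_5$ has the eigenvalue $-\cos(\pi/5)$, and $2\cos^2(\pi/5)>1$. So it is reconstructible on the cubic tree.

The Petersen graph lies between $C_5$ and the Clebsch graph, and the latter receives all cubic graphs of large girth [6]. For the Petersen graph the Kesten–Stigum quantity is $2(2/3)^2<1$, so this obstacle disappears. By Theorem 3, a positive answer to the next problem would show that it also receives all cubic graphs of large girth.

**Problem 1.** Is the simple random walk on the Petersen graph non-reconstructible on the cubic tree?

### 6.2 The girth

Theorem 12 is proved by compactness, so our argument gives no explicit value of $g$.

**Problem 2.** Find an explicit $g$ for which Theorem 1 holds.

## References

1. Á. Backhausz, B. Gerencsér, V. Harangi, M. Vizer, *Correlation bound for distant parts of factor of IID processes*, arXiv:1603.08423.
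2. Á. Backhausz, B. Szegedy, *On large girth regular graphs and random processes on trees*, arXiv:1406.4420.
3. A. Bernshteyn, *The Johansson–Molloy theorem for DP-coloring*, Random Structures Algorithms 54 (2019).
4. L. Bowen, *The ergodic theory of free group actions: entropy and the f-invariant*, Groups Geom. Dyn. 4 (2010).
5. M. DeVos, J. Nešetřil, A. Raspaud, *On flow and tension-continuous maps*, KAM-DIMATIA Series 567 (2002).
6. M. DeVos, R. Šámal, *High-girth cubic graphs are homomorphic to the Clebsch graph*, arXiv:math/0602580.
7. J. Díaz, A. Kaporis, G. Kemkes, L. Kirousis, X. Pérez, N. Wormald, *On the chromatic number of a random 5-regular graph*, J. Graph Theory 61 (2009).
8. Z. Dvořák, L. Postle, *Correspondence coloring and its application to list-coloring planar graphs without cycles of lengths 4 to 8*, J. Combin. Theory Ser. B 129 (2018).
9. P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in: Infinite and Finite Sets, North-Holland, 1975.
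10. A. Galluccio, L. Goddyn, P. Hell, *High-girth graphs avoiding a minor are nearly bipartite*, J. Combin. Theory Ser. B 83 (2001).
11. H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter, 1988.
12. B. Grünbaum, *A problem in graph coloring*, Amer. Math. Monthly 77 (1970).
13. R. Holley, *Free energy in a Markovian model of a lattice spin system*, Comm. Math. Phys. 23 (1971).
14. T. Jensen, B. Toft, *Graph Coloring Problems*, Wiley, 1995.
15. H. Kesten, B. Stigum, *Additional limit theorems for indecomposable multidimensional Galton–Watson processes*, Ann. Math. Statist. 37 (1966).
16. J. H. Kim, *On Brooks' theorem for sparse graphs*, Combin. Probab. Comput. 4 (1995).
17. M. Mézard, A. Montanari, *Reconstruction on trees and spin glass transition*, J. Stat. Phys. 124 (2006).
18. D. Nam, A. Sly, L. Zhang, *Ising model on trees and factors of IID*, arXiv:2012.09484.
19. J. Nešetřil, R. Šámal, *Tension continuous maps—their structure and applications*, arXiv:math/0503360.
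20. OpenAI, *The exact reconstruction threshold for the three-state symmetric channel*, preprint, 25 September 2026, github.com/openai/math.
21. OpenAI, *The sharp factor-of-IID threshold for the free Ising model on regular trees*, preprint, 26 September 2026, github.com/openai/math.
22. L. Shi, N. Wormald, *Colouring random 4-regular graphs* and *Colouring random regular graphs*, Combin. Probab. Comput. 16 (2007).
23. C. Shriver, *Free energy, Gibbs measures, and Glauber dynamics for nearest-neighbor interactions*, Comm. Math. Phys. 398 (2023).
24. A. Sly, *Reconstruction of random colourings*, arXiv:0802.3487.
25. T. Łuczak, *A note on the sharp concentration of the chromatic number of random graphs*, Combinatorica 11 (1991).
26. N. Wormald, *Models of random regular graphs*, in: Surveys in Combinatorics 1999, Cambridge University Press.
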